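# The Topological Rokhlin Conjecture and Exotic Quotients of Complex Surfaces by Complex Conjugation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rokhlin conjectured that the Arnold surfaces of a real plane curve of even degree are unknotted in $S^4=\mathbb{CP}^2/\mathrm{conj}$. We prove this in the topological category for every nonsingular curve with real points. The proof includes the fact that every smooth surface in $S^4$ with knot group $\mathbb Z/2$ is topologically unknotted. In the smooth category we show that quotients of real double planes have vanishing Seiberg–Witten invariants, and that the Generalized Rokhlin Conjecture is false: there are simply connected real surfaces whose quotients are homeomorphic, but not diffeomorphic, to connected sums of $\mathbb{CP}^2$ and $\overline{\mathbb{CP}}{}^2$.

## §1. Introduction

Let $X$ be a nonsingular complex surface with an anti-holomorphic involution $\mathrm{conj}$. The orbit space $Y=X/\mathrm{conj}$ is a smooth oriented 4-manifold, doubly covered by $X$ with branching along the real part $X_{\mathbb R}$. Following Finashin [F1], we call $X$ a *CDQ-surface* if $Y$ is *completely decomposable*, that is, diffeomorphic to a connected sum of copies of $\mathbb{CP}^2$, $\overline{\mathbb{CP}}{}^2$ and $S^2\times S^2$. When $X$ is a double plane, $Y$ is in turn a double covering of $S^4$ branched along an *Arnold surface*. Rokhlin conjectured that these surfaces are standard.

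Akbulut [Ak] proved the CDQ-property for a series of double planes branched along maximal nests. Finashin proved the Rokhlin Conjecture for $L$-curves, the perturbations of generic arrangements of real lines [F1, Theorem 3.1], and for most sextics; further line arrangements are treated in [F2]. The weaker conjecture that the complement of an Arnold surface has abelian fundamental group was also known for $L$-curves [F0]. A proof of the full conjecture was announced in the preprint [Ni]. We know of no published version or confirmation of it, and we do not use it.

In §2 we prove the Rokhlin Conjecture up to homeomorphism for all curves. The proof rests on two results. In §3 we show that the complement of an Arnold surface has cyclic fundamental group. In §4 we show that a smooth surface in $S^4$ with group $\mathbb Z/2$ is topologically standard. For nonorientable genus $h$ and normal Euler number $e$ this was known when $|e|\ne2h$ or $h\le5$ [La, COP, Pe], and it fails for locally flat surfaces with $h\ge9$ [CG]. The missing case is needed here, since it occurs for the curves of degree $\ge10$ that attain equality in the Petrovsky inequalities.

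In §5 we prove Akbulut's conjecture, as stated in [F2], that the Seiberg–Witten invariants of $Y$ vanish for real double planes. In [F2] this is shown for perturbations of curves with two nonsingular transverse components.

In §6 we show that the smooth statement fails when the plane is replaced by other CDQ-surfaces. Finashin and Shustin [FSh] found simply connected spin quotients of nonzero signature, which are not completely decomposable for homological reasons. In our examples the obstruction is purely smooth: $Y$ is a surface of general type with its orientation reversed.

We do not decide the smooth Rokhlin Conjecture for plane curves. It does not follow formally from the topological one, because exotic knottings in $S^4$ exist [FKV].

## §2. The Rokhlin Conjecture in the topological category

Let $P$ be a connected nonsingular real projective surface and $q\colon P\to Q=P/\mathrm{conj}$ the quotient map. Let $L$ be a real line bundle on $P$, and let $f$ be a real section of $L^{2}$ with nonsingular zero curve $A$. Such curves are called *even*. The sign of $f$ is well defined on $P_{\mathbb R}$, and we put
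$$W=\{x\in P_{\mathbb R}: f(x)\ge0\},\qquad \mathfrak A=q(A)\cup W\subset Q .$$
The closed surface $\mathfrak A$ has a corner along $A_{\mathbb R}$, which can be smoothed by a homeomorphism of $Q$. It is the *Arnold surface* of $f$. The second Arnold surface of $A$ is that of $-f$.

Let $X=\{w^2=-f\}\subset L$ with its natural real structure. Then $Y=X/\mathrm{conj}$ is the double covering of $Q$ branched along $\mathfrak A$ [F1, §§2, 5].

We write $\mathbb{RP}^2$ and $\overline{\mathbb{RP}}{}^2$ for the two unknotted projective planes in $S^4$. Their double branched coverings are $\mathbb{CP}^2$ and $\overline{\mathbb{CP}}{}^2$. A surface in $S^4$ is *standard* if it is a connected sum of unknotted tori or of unknotted projective planes. It is *topologically standard* if an orientation preserving homeomorphism of $S^4$ carries it to a standard surface.

**2.1. Theorem.** *Let $A\subset\mathbb{CP}^2$ be a nonsingular real curve of degree $2k$ with $A_{\mathbb R}\neq\varnothing$. Then both Arnold surfaces of $A$ are topologically standard. More precisely, put*
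$$a=\tfrac12(k-1)(k-2),\qquad b=\tfrac32k(k-1)+1-\chi(W).$$
*Up to homeomorphism of $S^4$, the surface $\mathfrak A$ is the sum of $a$ unknotted tori if it is orientable, and is $a\,\mathbb{RP}^2\,\#\,b\,\overline{\mathbb{RP}}{}^2$ otherwise.*

**2.2. Corollary.** *The topological type of the pair $(S^4,\mathfrak A)$ is determined by the degree of $A$, by $\chi(W)$, and by whether $\mathfrak A$ is orientable.*

*Proof of Theorem 2.1.* The surface $\mathfrak A$ is connected, because $A$ is connected and every component of $W$ has boundary. By Theorem 3.1 below, $\pi_1(S^4-\mathfrak A)$ is cyclic. By Alexander duality it is $\mathbb Z$ if $\mathfrak A$ is orientable and $\mathbb Z/2$ otherwise.

We have $b_2^+(X)=2a+1$, $b_2^-(X)=3k(k-1)+1$ and $\chi(X_{\mathbb R})=2-2\chi(W)$. The formulas of [F1, 7.4],
$$b_2^+(Y)=\tfrac12\big(b_2^+(X)-1\big),\qquad b_2^-(Y)=\tfrac12\big(b_2^-(X)+\chi(X_{\mathbb R})-1\big),$$
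give $b_2^+(Y)=a$ and $b_2^-(Y)=b$.

If $\mathfrak A$ is nonorientable, it is topologically standard by Corollary 4.2 below. The numbers of summands of the two kinds are $b_2^\pm(Y)$.

If $\mathfrak A$ is orientable of genus $g$, then $Y$ has signature $0$ and $b_2(Y)=2g$. Hence $g=a$, and in particular $g\ne2$. A locally flat orientable surface in $S^4$ with group $\mathbb Z$ and genus $g\ne1,2$ is topologically standard ([FQ] for $g=0$, and [CP] for $g\ge3$). If $g=1$, then $A$ is a sextic and $W$ is orientable. In that case $\mathfrak A$ is even smoothly standard by [F1, Theorem 7.2]. ∎

## §3. Complements of Arnold surfaces

**3.1. Theorem.** *Let $A\subset P$ be a nonsingular, even, ample real curve whose Arnold surface $\mathfrak A$ is connected. Then a meridian of $\mathfrak A$ generates a normal subgroup of $\pi_1(Q-\mathfrak A)$, with quotient $\pi_1(Q)$. In particular, $\pi_1(Q-\mathfrak A)$ is cyclic if $Q$ is simply connected.*

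The proof is an equivariant form of the Morse-theoretic proof of the Lefschetz theorem [AF]. Its last step is familiar from Nori's work [No].

*Proof.* Let $T$ be a tubular neighborhood of $\mathfrak A$ in $Q$. We first show that
$$\pi_1(T-\mathfrak A)\to\pi_1(Q-\mathfrak A)\quad\text{is onto.}\tag{1}$$

Choose a conj-invariant Hermitian metric of positive curvature on $L^2$. The function $\rho=-\log\|f\|^2$ on $U=P-A$ is invariant, proper, bounded below and strictly plurisubharmonic. It has no critical points near $A$, since $A$ is nonsingular. After a $C^2$-small invariant perturbation with compact support, $\rho$ is a Morse function [Wa] and is still strictly plurisubharmonic. It then has finitely many critical points, all of index at most $2$.

Let $\Phi_s$ be the ascending gradient flow of $\rho$ for a complete invariant metric on $U$, rescaled if necessary so that it is defined for all $s$. It commutes with conj, and therefore preserves $U-P_{\mathbb R}$. The set $K$ of points that flow to critical points is a finite union of immersed manifolds of dimension at most $2$. Along every other trajectory $\rho\to\infty$. Choose $R$ above all critical values and so large that $V=\{\rho>R\}$ satisfies $q(V)\subset T$. Take the base point in $q(V-P_{\mathbb R})$.

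By general position, a loop in $Q-\mathfrak A$ can be moved off the surface $P_{\mathbb R}$. It then lifts to a path $\delta$ in $U-P_{\mathbb R}$ whose ends lie in $V$ and are equal or conjugate. By general position again, we may assume that $\delta$ misses $K$. Since $V$ is open and forward invariant, compactness gives $\Phi_s(\delta)\subset V$ for large $s$.

The paths $q\Phi_s(\delta)$ are loops in $Q-\mathfrak A$ for all $s\ge0$, and their base point stays in $q(V)$. So the original loop is homotopic to a loop in $T-\mathfrak A$. This proves (1).

The space $T-\mathfrak A$ is homotopy equivalent to a circle bundle over $\mathfrak A$, so the meridian generates a normal subgroup of its fundamental group. By (1), the same holds in $\pi_1(Q-\mathfrak A)$. Finally, killing the meridian in $\pi_1(Q-\mathfrak A)$ gives $\pi_1(Q)$. ∎

## §4. Unknotting of nonorientable surfaces

In this section $F\subset S^4$ is a closed connected locally flat surface with $\pi_1(S^4-F)=\mathbb Z/2$. Such a surface is nonorientable, and we put $h=2-\chi(F)$. Let $Y$ be the double covering of $S^4$ branched along $F$, and $\iota$ its covering involution. We use normal bundles, transversality and generic immersions in the topological category [FQ, Chapters 8, 9]. Uniqueness of normal bundles makes connected sums of locally flat surfaces well defined (cf. [Li]).

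**4.1. Theorem.** *$F$ is topologically standard if and only if the intersection form of $Y$ is diagonalizable over $\mathbb Z$.*

**4.2. Corollary.** *$F$ is topologically standard if it is smooth, or if $h\le8$.*

The proof splits off projective planes one at a time. It uses two known theorems. The first says that $F$ is topologically standard if $h=1$ [La; COP, Theorem A]. The second is the following form of Freedman's embedding theorem, in which $\lambda$ and $\mu$ are the intersection and self-intersection numbers over $\mathbb Z[\pi_1]$.

**4.3. Theorem** ([FQ, §5.1], [PRT], [KPRT, Theorem 1.2]). *Let $E$ be a connected 4-manifold with finite fundamental group, and $D$ a generically immersed disc in $E$ whose boundary is embedded in $\partial E$. Suppose that $\mu(D)=0$, and that $\lambda(D,S)=1$ for an immersed sphere $S$ with trivial normal bundle. Then $D$ is regularly homotopic rel boundary to a locally flat embedded disc which meets some immersed sphere transversally in exactly one point.*

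The Kervaire–Milnor invariant that appears in [KPRT] vanishes here, because the dual sphere $S$ is framed.

Let $N$ be a closed tubular neighborhood of $F$ and $E$ the closure of its complement. Write $Y=\widetilde E\cup\widetilde N$. Then $\widetilde E$ is the universal covering of $E$, so $Y$ is simply connected and $\pi_2(E)=H_2(\widetilde E)$. Let $j\colon H_2(\widetilde E)\to H_2(Y)$ be induced by inclusion. We need three facts.

1. $H_2(Y)$ is free of rank $h$, since $\chi(Y)=4-\chi(F)$.
2. $\iota_*=-1$ on $H_2(Y)$, since $1+\iota_*$ factors through $H_2(S^4)=0$ by transfer.
3. The image of $j$ has index at most $2$, since $H_2(Y,\widetilde E)\cong H^2(F)=\mathbb Z/2$. It consists of classes of even square, since $\widetilde E$ is spin.

Let $\gamma\subset F$ be a simple closed curve. Twisting a section of the circle bundle $\partial E\to F$ over $\gamma$ changes its class in $\pi_1(E)$ by a meridian. So some section bounds a generically immersed disc $D\subset E$. We call $D$ a *membrane* on $\gamma$.

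Fix an oriented lift $\widetilde D\subset\widetilde E$. The boundaries of $\widetilde D$ and $\iota\widetilde D$ are joined in $\widetilde N$ by an annulus made of diameters of the normal discs over $\gamma$. This annulus together with $\widetilde D$ and $-\iota\widetilde D$ forms an immersed oriented sphere $\Sigma(D)\subset Y$.

**4.4. Lemma.** *There is an isometry $\theta\colon H_1(F;\mathbb Z/2)\to H_2(Y;\mathbb Z/2)$ such that $\theta[\gamma]=[\Sigma(D)]$ for every membrane $D$ on every curve $\gamma$. In particular, the intersection form of $Y$ is odd.*

*Proof.* Put two curves $\gamma,\gamma'$ and their membranes $D,D'$ in general position. The spheres $\Sigma(D)$ and $\Sigma(D')$ meet transversally at each point of $\gamma\cap\gamma'$, and their other intersection points are paired by $\iota$. Hence
$$\Sigma(D)\cdot\Sigma(D')\equiv\gamma\cdot\gamma'\pmod 2 .$$
By nondegeneracy and fact 1, a basis of curves gives a basis of spheres. This defines the isometry $\theta$. Pairing with this basis shows that $[\Sigma(D)]=\theta[\gamma]$ for all $\gamma$ and $D$. The form of $Y$ is odd because $F$ contains a one-sided curve. ∎

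By fact 3, the image of $j$ is therefore exactly the set of classes of even square.

**4.5. Lemma.** *Suppose that $e\in H_2(Y)$ has square $\pm1$ and that the lattice $e^\perp$ is odd. Then $F$ is the connected sum of an unknotted projective plane and a surface $F'$ with $\pi_1(S^4-F')=\mathbb Z/2$. The double branched covering of $F'$ has intersection form $e^\perp$.*

*Proof.* Fix $e'\in e^\perp$ of odd square. Let $\gamma$ be a simple closed curve with $\theta[\gamma]=e$ mod $2$, and let $D$ be a membrane on $\gamma$.

*A rim class.* By Lemma 4.4, the curve $\gamma$ is one-sided, and its complement is nonorientable because of $e'$. So $\gamma$ lies in a punctured Klein bottle, and some two-sided simple closed curve $\alpha\subset F$ meets it transversally once.

The part of $\partial\widetilde E$ over $\alpha$ is a torus. It bounds a solid torus in $\widetilde N$, and $\iota$ acts on it by rotating the fibers. Pushed into $\widetilde E$, it meets each of $\widetilde D$ and $\iota\widetilde D$ once. With a suitable orientation, its class $r\in H_2(\widetilde E)$ satisfies
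$$jr=0,\qquad \iota r=r,\qquad \widetilde D\cdot r=\iota\widetilde D\cdot r=1 .$$
Since $jr=0$, the class $r$ is orthogonal to all of $H_2(\widetilde E)$. So these equalities persist when we modify $D$ in its interior.

*The homology class.* Tubing $D$ to a sphere of class $x\in H_2(\widetilde E)$ adds $jx-\iota_*jx=2jx$ to $[\Sigma(D)]$. At the start,
$$[\Sigma(D)]=e+2y=-e+2(y+e)$$
for some $y$. One of $y$ and $y+e$ has even square, and so lies in the image of $j$. Replacing $e$ by $-e$ if necessary, we can therefore arrange that $[\Sigma(D)]=e$.

*The self-intersection number.* We have $\mu(D)=\mu_1+\mu_\iota\,\iota$ with $\mu_1,\mu_\iota\in\mathbb Z$. A double point with nontrivial group element lifts to two points of $\widetilde D\cap\iota\widetilde D$ of the same sign. Hence $2\mu_\iota=\widetilde D\cdot\iota\widetilde D$.

Tubing $D$ to a sphere of class $mr$ changes $\widetilde D\cdot\iota\widetilde D$ by $2m$ and preserves $[\Sigma(D)]$. So we can make $\mu_\iota=0$. Adding local kinks then makes $\mu_1=0$.

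*A dual sphere.* The class $e+e'$ has even square, so there is $x\in H_2(\widetilde E)$ with $jx=\pm(e+e')$ and $e\cdot jx=1$. The last equality says that $\widetilde D\cdot x-\iota\widetilde D\cdot x=1$. The class $s=x-(\iota\widetilde D\cdot x)\,r$ then satisfies
$$\widetilde D\cdot s=1,\qquad \iota\widetilde D\cdot s=0 .$$
Thus an immersed sphere $S\subset E$ representing $s$ has $\lambda(D,S)=1$. Since $E$ is spin, the normal Euler number of $S$ is even, and local kinks make it zero.

By Theorem 4.3, we may now assume that $D$ is embedded and has a geometrically dual sphere. We still have $[\Sigma(D)]=e$.

*The splitting.* Extend $D$ through $N$ along the normal radii to $\gamma$, and slightly beyond. A thickening of the extended disc is a ball $B=D^2\times D^2$. It meets $F$ in a band $M$, formed by diameters of the second factor over the circle $\gamma$. Let $m$ be the number of half-turns of these diameters.

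The preimage of $B$ in $Y$ is a tubular neighborhood of the embedded sphere $\Sigma(D)$. Its normal bundle is glued from two trivial bundles by reflections in the diameters, so its Euler number is $\pm m$. Hence $m=\pm1$. Thus $\partial M$ is unknotted in $\partial B$, and $(B,M)$ is a punctured unknotted projective plane.

Let $F'$ be obtained from $F$ by replacing $M$ with an unknotted disc in $B$. Then $F$ is the sum of $F'$ and an unknotted projective plane, and the covering of $F'$ has form $e^\perp$. Moreover,
$$\pi_1(S^4-F')=\pi_1\big(S^4-(F\cup B)\big)=\pi_1(E-D).$$
The dual sphere shows that a meridian of $D$ is null-homotopic in $E-D$. So this group equals $\pi_1(E)=\mathbb Z/2$. ∎

*Proof of Theorem 4.1.* Necessity is clear. For sufficiency we use induction on $h$, the case $h=1$ being known. If $h\ge2$, take for $e$ a vector of a diagonal basis. Then $e^\perp$ is diagonal and nonzero, hence odd. Lemma 4.5 applies, and the induction hypothesis applies to $F'$. ∎

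*Proof of Corollary 4.2.* The form of $Y$ is odd by Lemma 4.4. An odd unimodular form is diagonalizable if it is indefinite or has rank at most $8$. If $F$ is smooth, so is $Y$, and a definite form is then diagonalizable by Donaldson's theorem [D]. ∎

**Remark.** The corollary settles the values $h=6,7,8$ left open in [CG]. The oddness of $e^\perp$ in Lemma 4.5 cannot be dropped: [CG] realizes the form $E_8\oplus\langle1\rangle$, whereas a surface $F'$ with group $\mathbb Z/2$ cannot have the even form $E_8$.

## §5. Deformations and Seiberg–Witten invariants

We return to the smooth category. In this section and the next we use the following result of Finashin.

**5.1. Theorem** ([F1, 5.3, 5.4]). *Let $Q$ be simply connected, and let $f_0,f_1,h$ be real sections of $L$. Suppose that the curves $f_0=0$ and $f_1=0$ intersect, transversally and only at real points, and that $h\ne0$ at these points. Suppose also that the curve $f_0+if_1=0$ is nonsingular and connected, of genus $g$. Then for $f=\varepsilon h^2-f_0^2-f_1^2$, with small $\varepsilon>0$, the region $W$ consists of small discs and*
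$$Y\cong Q\,\#\,Q\,\#\,g(S^2\times S^2).$$

In [F1] the imaginary member of the pencil is taken close to a nonsingular real one. The version above follows by a rigid isotopy, because the nonsingular members $f_0+zf_1=0$ with $\operatorname{Im}z>0$ form a connected family.

**5.2. Theorem.** *Let $X$ be a double plane branched along a nonsingular real curve of degree $2k\ge8$, with $X_{\mathbb R}\ne\varnothing$. Then the Seiberg–Witten invariants of $Y$ vanish.*

*Proof.* Along a generic path of real forms $f_t$, the manifold $Y_t$ changes only when the curve acquires a real node. By [F1, 4.1, 4.2, 4.4], the changes are as follows.

- If the node is a saddle or a local maximum of $f_t$, then $Y_t$ is blown up or blown down.
- If the node is a local minimum, and a small disc of $\{f_t<0\}$ disappears, then $Y_t$ is rationally blown down along a sphere of square $-4$.

Since $b_2^+(Y_t)=\frac12(k-1)(k-2)>1$, each of these operations preserves the vanishing of the invariants [FS1, FS2]. This is the criterion of [F1, 4.6]. It therefore suffices to reach $f$ from a form with completely decomposable quotient, by a path on which no component of $\{f_t<0\}$ is born.

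Fix a positive definite form $p$ of degree $2k$. Let $f_*=\varepsilon h^2-f_0^2-f_1^2$ be as in Theorem 5.1, with $P=\mathbb{CP}^2$ and $f_0,f_1,h$ of degree $k$. Its quotient is completely decomposable. For small $\varepsilon$, the only critical points of $f_*/p$ in $\{f_*\ge0\}$ are $k^2$ nondegenerate maxima. Perturb $p$ so that the pencils $f_*-tp$ and $f-tp$ are transverse to the discriminant, and choose $t_0$ large. The path has three parts.

1. Follow $f_*-tp$ from $t=0$ to $t=t_0$. Only local maxima are crossed.
2. Pass to $f-t_0p$ by a generic path in the convex cone of negative definite forms. No real node occurs.
3. Follow $f-tp$ from $t=t_0$ to $t=0$. The set $\{f-tp<0\}$ decreases, so none of its components is born. ∎

## §6. The Generalized Rokhlin Conjecture

The Generalized Rokhlin Conjecture [F1, 5.1] asserts that a connected Arnold surface is standard whenever $P$ is a CDQ-surface and $A$ is a nonsingular even real curve with real points. We need only one consequence of standardness: it makes $X$ a CDQ-surface [F1, 5.2]. We write $-M$ for $M$ with the reversed orientation.

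Fix $n\ge3$ and real numbers $a_1<\dots<a_n$. Let $\mathcal V$ be the space of complex polynomials $\varphi(t)$ of degree at most $2$, and put
$$P_n=\{[x]\in\mathbb{CP}^{n-1}:\ x_i^2=\varphi(a_i)\text{ for some }\varphi\in\mathcal V\text{ and all }i\}.$$
This is an intersection of $n-3$ real quadrics. It is also the Galois covering of the plane $\mathbb P(\mathcal V)$ with group $G=\{\pm1\}^n/\pm1$, branched along the lines $L_i=\{\varphi(a_i)=0\}$. These lines are in general position, so $P_n$ is nonsingular. It is simply connected by the Lefschetz theorem.

The coefficients of $\varphi$ are real quadratic forms in $x$, so its discriminant $\Delta$ is a real quartic form. For small $\varepsilon>0$ we put
$$f=\Delta-\varepsilon\sum x_i^4,$$
and define $A$, $\mathfrak A$, $X$ and $Y$ as in §2, with $L=\mathcal O(2)$.

**6.1. Theorem.** *$P_n$ is a CDQ-surface. The curve $A$ is nonsingular and has real points, and $\mathfrak A$ is connected. The surface $X$ is simply connected, $X_{\mathbb R}\neq\varnothing$, and $Y$ is diffeomorphic to $-P_n$.*

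**6.2. Corollary.** *For odd $n\ge7$, the quotient $Y$ is homeomorphic to a completely decomposable manifold, but is not completely decomposable. The surface $\mathfrak A\subset P_n/\mathrm{conj}$ is not standard, although its complement has cyclic fundamental group. For $n=7$, the manifold $Y$ is an exotic $63\,\mathbb{CP}^2\,\#\,15\,\overline{\mathbb{CP}}{}^2$.*

*Proof of Corollary 6.2.* The canonical class of $P_n$ is $(n-6)H$, where the hyperplane class $H$ is primitive. For odd $n\ge7$, the surface $P_n$ is therefore not spin and has $b_2^+>1$. By Freedman's theorem it is homeomorphic to a completely decomposable manifold. It is not diffeomorphic to one, since it has a nonzero Seiberg–Witten invariant [Wi]. The same holds for $-P_n$.

The statement about the fundamental group is Theorem 3.1. For $n=7$ we have $c_1^2=16$ and $c_2=80$, which gives $b_2^+(P_7)=15$ and $b_2^-(P_7)=63$. ∎

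The proof of Theorem 6.1 uses the fact that conjugating one factor reverses the orientation of a product of curves. The same operation underlies the dual surfaces of [BP].

*Proof of Theorem 6.1.*

**Step 1: the curve.** The conic $\Delta=0$ in $\mathbb P(\mathcal V)$ meets $L_i$ only at the point $(t-a_i)^2$, where it is tangent to $L_i$. Hence its preimage $A_0\subset P_n$ can be singular only over these $n$ points. The points over them are real, with $x_j=\pm(a_j-a_i)$.

Near such a point, normalize $\varphi=(t-a_i)^2+u(t-a_i)+x_i^2$. Then $(u,x_i)$ are real local coordinates and $\Delta=u^2-4x_i^2$. So the singularities of $A_0$ are real nodes with real branches. Since $\sum x_i^4$ does not vanish there, $A$ is nonsingular for small $\varepsilon$, and it has real points.

The real part of $P_n$ is a union of copies of the polygon $\{\varphi(a_i)\ge0\text{ for all }i\}$. Each copy contains positive definite polynomials, at which $f<0$. So $X_{\mathbb R}\neq\varnothing$, no component of $W$ is closed, and $\mathfrak A$ is connected.

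The proof of Theorem 3.1, carried out without the involution, shows that $\pi_1(P_n-A)$ is generated by a meridian. Hence $X$ is simply connected.

**Step 2: an orientation reversing symmetry.** Let $X_0=\{w^2=-\Delta\}$ be the nodal limit of $X$, and let $\sigma$ be its involution $w\mapsto-w$. Thus $X_0/\sigma=P_n$. Consider the nonsingular real curve
$$C=\{[y]\in\mathbb{CP}^{n-1}:\ y_i^2=\psi(a_i)\text{ for some }\psi=\psi_1t+\psi_0\text{ and all }i\}.$$
It is a $G$-covering of $\mathbb{CP}^1$. For points $y,z\in C$ with polynomials $\psi,\eta$, put
$$x_i=y_iz_i,\qquad w=\sqrt{-1}\,(\psi_1\eta_0-\psi_0\eta_1).$$
Then $\varphi=\psi\eta$ and $w^2=-\Delta$, so we obtain a holomorphic map $C\times C\to X_0$.

A point of $X_0$ is a point of $P_n$ together with an ordering of the linear factors of $\varphi$. It follows that the map is onto, and that each fiber lies in a $G\times G$-orbit. The stabilizer of $x$ in $G$ is generated by the sign changes of its zero coordinates, and each of these fixes $y$ or $z$. Hence the fibers are exactly the orbits of the diagonal action, and
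$$X_0=(C\times C)/G .$$
The diagonal action is free except where $y_i=z_i=0$ for some $i$, that is, except over the nodes.

From the formulas, $\sigma$ and conj are induced by
$$(y,z)\mapsto(z,y)\qquad\text{and}\qquad(y,z)\mapsto(\bar z,\bar y).$$
The involution $(y,z)\mapsto(y,\bar z)$ commutes with $G$, so it descends to an involution $\kappa$ of $X_0$. It permutes the nodes, is an orientation reversing diffeomorphism away from them, and satisfies
$$\kappa\circ\sigma=\mathrm{conj}\circ\kappa .$$

Take small round balls in $P_n$ about the nodes of $A_0$. Let $U\subset X_0$ be the image under $\kappa$ of their preimage. It is a conj-invariant neighborhood of the nodes, star-shaped in local coordinates on $C\times C$. The smooth structure on the quotient by an involution with fixed set of codimension $2$ is unique up to diffeomorphism. Therefore $\kappa$ gives
$$(X_0-\operatorname{Int}U)/\mathrm{conj}\ \cong\ -(P_n-\text{open balls}).\tag{2}$$

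**Step 3: smoothing the nodes.** Equivariantly, $X$ is obtained from $X_0$ by replacing the components of $U$ with Milnor fibers. By Step 1 and the Morse lemma, each Milnor fiber is given in suitable real coordinates by
$$w^2+\xi_1^2-\xi_2^2=\varepsilon .$$
It is an invariant tubular neighborhood of the sphere on which $w$ and $\xi_1$ are real and $\xi_2$ is imaginary. On this sphere conj acts as a reflection. The quotient of the Milnor fiber is therefore a regular neighborhood of a smoothly embedded disc, that is, a 4-ball.

By (2), the manifolds $Y$ and $-P_n$ are obtained from the same manifold by filling its boundary spheres with balls. They are diffeomorphic by Cerf's theorem [Ce].

**Step 4: $P_n$ is a CDQ-surface.** We show by induction that $Q_n=P_n/\mathrm{conj}$ is a connected sum of copies of $S^2\times S^2$. For $n=3$ we have $P_3=\mathbb{CP}^2$ and $Q_3=S^4$.

For $n\ge4$, Lagrange interpolation gives positive numbers $\alpha,\beta,\gamma_0$ such that $\varphi(a_n)=\ell_{\gamma_0}(\varphi)$, where
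$$\ell_\gamma(\varphi)=\alpha\varphi(a_{n-1})+\beta\varphi(a_1)-\gamma\varphi(a_{n-2})=\alpha x_{n-1}^2+\beta x_1^2-\gamma x_{n-2}^2 .$$
Thus $P_n$ is the double covering $x_n^2=\ell_{\gamma_0}$ of $P_{n-1}$.

The curve $\ell_\gamma=0$ in $P_{n-1}$ is nonsingular provided that $\ell_\gamma$ does not vanish at the vertices $\varphi=(t-a_i)(t-a_j)$, $i<j<n$. Let $0<\gamma\le\gamma_0$. There are two cases.

- If $\varphi(a_{n-2})\ge0$, then $\ell_\gamma(\varphi)\ge\varphi(a_n)>0$.
- If $\varphi(a_{n-2})<0$, then $\ell_\gamma(\varphi)>0$, because $\varphi(a_1)\ge0$ and $\varphi(a_{n-1})\ge0$.

So we may make $\gamma$ arbitrarily small without changing the quotient of the double covering.

The form $\ell_0$ vanishes at only one vertex, namely $(t-a_1)(t-a_{n-1})$. The points over it are the points $x_1=x_{n-1}=0$. They are real, since all the other $a_i$ with $i<n$ lie between $a_1$ and $a_{n-1}$. At these points $x_1,x_{n-1}$ are local coordinates and $x_{n-2}\ne0$. Hence the hyperplane section $\sqrt\alpha\,x_{n-1}+i\sqrt\beta\,x_1=0$ is nonsingular, and it is connected.

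Theorem 5.1 now applies to $f=-\ell_\gamma$. It gives $Q_n\cong Q_{n-1}\,\#\,Q_{n-1}\,\#\,g(S^2\times S^2)$, where $g$ is the genus of a hyperplane section of $P_{n-1}$. ∎

**Remarks.**

1. The curve $A_0$ is the union of the $2^{n-1}$ real lines $x_i=\pm(\psi_1a_i+\psi_0)$, and its singularities are real nodes. So $A$ is the analogue on $P_n$ of an $L$-curve, and [F1, Theorem 3.1] does not extend to intersections of quadrics.

2. The map $\kappa$ descends to an orientation reversing homeomorphism of $Q_n$ that carries the real part of $P_n$ to the Arnold surface of $A_0$. Thus this Arnold surface is the mirror image of the real part of a complex surface.

3. By Theorems 2.1 and 5.2, a plane counterexample to the smooth Rokhlin Conjecture would be an exotic knotting, and the Seiberg–Witten invariants of $Y$ would vanish. Theorem 6.1 shows that those of $-Y$ need not vanish in general. We do not know whether they can be nonzero for a double plane.
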